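\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\setlist[enumerate,1]{label=(\arabic*)}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\Hg}{\mathrm{Hg}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\title{A strongly rational vertex operator algebra\\ for every hyperbolic S-fold word}
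\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Evans attached to each hyperbolic word $\varphi$ in the generators $L,R$ of $\mathrm{SL}(2,\Z)$ a sum $V_\varphi$ of modules for $\#L$ commuting Virasoro algebras. He proved by computer that it is a strongly rational vertex operator algebra for $\varphi=LR^{k-2}$, $5\le k\le11$, and Evans--Riesen have since announced two infinite families of odd trace. We prove, without computer calculation, that $V_\varphi$ is a strongly rational vertex operator algebra for every hyperbolic word. It has $2^{\#L}(\operatorname{tr}\varphi+1)$ simple modules, whose characters and modular data we determine. Adjoining one simple module gives a lattice vertex algebra with a deformed conformal vector, and this extension yields a near-group category $G+|G|$ with $G=\coker(\varphi-1)$, of odd or even order. Evans's conjecture for odd $k$ is a special case. Another consequence is that the Evans--Gannon modular data $\mathcal D^\omega\Hg_\nu$ is realised by the centre of a Haagerup--Izumi fusion category for every odd $\nu$ and every twist $\omega$.
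\end{abstract}

\tableofcontents

\section{Introduction}

Evans and Gannon proposed modular data for the doubles of Haagerup--Izumi and near-group categories by grafting two finite metric groups whose orders differ by $4$~\cite{EG11,EG14}. Non-unitary Galois conjugates of such data reappeared in the study of S-fold superconformal field theories~\cite{GK,GKL,JS}. These theories are labelled by \emph{hyperbolic words} $\varphi$, the cyclic words in $L=\begin{psmallmatrix}1&1\\0&1\end{psmallmatrix}$ and $R=\begin{psmallmatrix}1&0\\1&1\end{psmallmatrix}$ in which both letters occur. The two groups are $\coker(\varphi\mp1)$~\cite{EvW}.

Write $\varphi=LR^{k_1-2}\cdots LR^{k_N-2}$, so that $N=\#L$, all $k_a\ge2$, and some $k_a>2$. Let $t_a>1$ solve the cyclic system $t_a+t_{a-1}^{-1}=k_a$, and put $c_a=13-6(t_a+t_a^{-1})$. By closing up the chains of duality walls of Creutzig--Gaiotto~\cite{CG}, Evans~\cite[\S6.2]{Ev} was led to the sum of irreducible Virasoro modules
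\begin{equation}\label{eq:V}
V_\varphi=\bigoplus_{r_1,\dots,r_N\ge1\ \mathrm{odd}}\ \bigotimes_{a=1}^N L(c_a,h_{r_a,r_{a+1}}),\qquad r_{N+1}=r_1 .
\end{equation}
For $N>1$ his discussion is heuristic. For $N=1$ he constructed a simple vertex operator algebra $V_k$ on this space, matched it with an algebra of Flohr~\cite{Flohr}, and gave a computer-assisted proof of strong rationality for $5\le k\le11$. For $k=11$ he also constructed an extension $V_{11}\oplus M_{\chi_3}$ and used it to identify $\Rep V_{11}$. He conjectured the corresponding structure for all odd $k$~\cite[Conjecture~11.1]{Ev}.

Evans and Riesen~\cite{ER} have since announced strong rationality, the modular data and the associated untwisted Haagerup--Izumi category for $\varphi=L^\nu R^\nu$ with $\nu$ odd. They also report a companion manuscript that obtains twisted Haagerup--Izumi doubles from the family $N=1$.

We treat all hyperbolic words, with no condition on the trace. Put $n=\operatorname{tr}\varphi-2$ and $G=\coker(\varphi-1)$, a group of order $n$. Our results are as follows.

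\begin{enumerate}[label=(\Alph*)]
\item \textbf{The algebra} (\S\ref{sec:alg}). The space $V_\varphi$ is a simple, self-dual vertex operator algebra of CFT type and central charge $\#L-6\#R$. It is a conformal subalgebra of a lattice vertex algebra $U$ of rank $N$ with a deformed conformal vector. For $N=1$ it is Evans's $V_k$.
\item \textbf{Rationality and modular data} (\S\S\ref{sec:chars}--\ref{sec:rat}). The algebra $V_\varphi$ is $C_2$-cofinite and rational. It has $2^N(n+3)$ simple modules, and its modular data is given by Theorem~\ref{thm:mod}.
\item \textbf{The near-group category} (\S\ref{ssec:ng}). We have $U=V_\varphi\oplus X$ with $X$ simple, and $U$ is the only simple extension of this form. The $U$-modules in the centraliser of a group $(\Z/2)^N$ of simple currents form a near-group category of type $G+n$, whose centre we determine.
\item \textbf{Haagerup--Izumi categories} (\S\S\ref{ssec:hi}--\ref{sec:conj}). For odd $n$, $\Rep V_\varphi$ is the product of a pointed category and a factor of rank $n+3$. This factor is a Drinfeld centre if and only if $G$ has a Lagrangian subgroup $H$, and it is then the centre of a Haagerup--Izumi category for $G/H$. Up to Galois conjugation, every $\mathcal D^\omega\Hg_\nu$ arises in this way. All four parts of~\cite[Conjecture~11.1]{Ev} hold.
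\end{enumerate}

The proofs use the larger sum in which the $r_a$ in~\eqref{eq:V} may have either parity. It is generated by $N$ degenerate fields $\psi_a$ whose four-point functions are algebraic. Counting the degrees of these functions takes the place of computing relations in Zhu's algebra.

\paragraph{Relation to earlier work.}
The closest work is~\cite{ER}. Its outline for $L^\nu R^\nu$ already contains the deformed lattice realisation, the transport of the Virasoro classes round the cycle in the $C_2$-algebra, the parity currents, the refined characters, and the two condensations, which originate in~\cite{Ev}. We have consulted that announcement but not the two manuscripts to which it refers. We use no result from them, and we claim no priority for $L^\nu R^\nu$ with $\nu$ odd or for $N=1$ with $k$ odd.

For $\varphi=LR$, the algebra $U$ is the Urod algebra of Bershtein--Feigin--Litvinov~\cite{BFL}. For $N\ge2$, the first-order term of our deformation is the one used by Frenkel--Styrkas~\cite{FS}. Non-unitary near-group categories for all abelian groups of rank at most two were first constructed by Radchenko--Wheeler~\cite{RW}. Untwisted Haagerup--Izumi categories for all cyclic groups of odd order were constructed in~\cite{HuangTC,GSY}.

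\paragraph{What is not proved.}
We do not identify our fusion categories with those of~\cite{RW,HuangTC,GSY}. They have Galois conjugates with positive dimensions, but we do not show that these are unitary. For $k=11$ unitarity follows from~\cite{Ev}.

\section{Notation}\label{sec:not}

\subsection{Words and lattices}
Indices $a,b$ are read modulo $N$. We write $\N=\Z_{\ge0}$, $e_a$ for the standard basis of $\Z^N$, and $\ee=\sum_ae_a$. We order $\Z^N$ coordinatewise. The $t_a$ are periodic continued fractions. They are irrational, since each is fixed by a hyperbolic element of $\mathrm{SL}(2,\Z)$.

Let $\mathfrak h$ be the complex space with an orthogonal basis $x_1,\dots,x_N$ such that $x_a^2=2t_a$. For $p\in\mathfrak h$, let $p_a$ be its component in $\C x_a$. Put
\[
y_a=-x_a/t_a,\qquad \delta_a=x_a+y_a,\qquad \beta_a=x_a+y_{a-1},\qquad \delta=\sum_a\delta_a=\sum_a\beta_a .
\]
Thus $y_a^2=2/t_a$, $x_a\cdot y_a=-2$, and $x_a,y_a$ are linearly independent over $\Q$. Put $\beta_a^\pm=\beta_a$, except that $\beta_1^-=x_1-y_N$. Let $Q^\pm$ be the lattice with basis $\beta^\pm_a$, and let $2K^\pm$ be its Gram matrix. For $r\in\Q^N$, with the convention $r_{N+1}=\pm r_1$, we have
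\[
r^\pm:=\tfrac12\sum_ar_a\beta_a^\pm=\tfrac12\sum_a(r_ax_a+r_{a+1}y_a),\qquad
r^{\mathsf T}K^\pm r=\sum_a\big((r_a-r_{a+1})^2+(k_a-2)r_a^2\big).
\]
The matrices $K^\pm$ are integral, positive definite and congruent modulo $2$. We abbreviate $Q=Q^+$ and $K=K^+$.

In $\coker K^\pm$ the defining relations read $(e_{a+1},-e_a)=(e_a,-e_{a-1})\begin{psmallmatrix}k_a&-1\\1&0\end{psmallmatrix}$, with $e_{a+N}=\pm e_a$. Conjugation by $\begin{psmallmatrix}1&0\\1&-1\end{psmallmatrix}$ turns this matrix into $LR^{k_a-2}$. Hence
\[
G^\pm:=2(Q^\pm)^*/Q^\pm\cong\coker K^\pm\cong\coker(\varphi\mp1)
\]
have orders $n$ and $n+4$. We give them the quadratic forms $q_\pm(g)=g^2/2\bmod\Z$, and write $G=G^+$. The groups $D^\pm=(Q^\pm)^*/Q^\pm$ have order $2^N|G^\pm|$. Their $2$-torsion elements are the $r^\pm$ with $r\in(\Z/2)^N$.

\subsection{Virasoro modules}
Let $B=\bigotimes_aL(c_a,0)$, with Virasoro modes $L^a_j$, and put $L_j=\sum_aL_j^a$. Modules are grading-restricted generalised modules, so $L_0$ may have Jordan blocks. For $p\in\mathfrak h$ put
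\[
h_a(p)=\tfrac12p_a^2-\tfrac18\delta_a^2,\qquad h(p)=\sum_ah_a(p).
\]
A joint generalised eigenvector of the $L_0^a$ with eigenvalues $h_a(p)$ has \emph{momentum} $p$. The momentum is defined up to the signs of the $p_a$. Let $M(p)$ be the tensor product of the Verma modules with these weights, and $L(p)$ its simple quotient. The Kac weight $h_{r,s}$ of the $a$th factor corresponds to $p_a=\frac12(rx_a+sy_a)$. For $m\in\N^N$ put $B_m=L((m+\ee)^+)$. Its highest-weight vector $\Phi_m$ has weight
\[
\Delta_m=\tfrac14m^{\mathsf T}Km+\tfrac12\sum_a(k_a-2)m_a .
\]
We write $\psi_a=\Phi_{e_a}$. The sum~\eqref{eq:V} is $\bigoplus_{m\in2\N^N}B_m$.

We use the following facts about the Virasoro algebra at irrational $t$.
\begin{enumerate}[label=(V\arabic*)]
\item \cite{FF,IK} A Verma module is simple unless its weight is $h_{r,s}$ with $r,s\ge1$. In that case its only nonzero proper submodule is the Verma module of weight $h_{r,-s}=h_{r,s}+rs$, generated by a singular vector that is monic in $L_{-1}$. For $r,s\in\Z$, the Fock module of charge $\frac12((1-r)x+(1-s)y)$ is the dual of a Verma module if $r,s\ge1$, and is a Verma module otherwise.
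\item \cite{CJORY} The $C_1$-cofinite modules form a semisimple ribbon category, with simple objects $L(c,h_{r,s})\cong L(c,h_{r,1})\boxtimes L(c,h_{1,s})$, $r,s\ge1$, and $\mathfrak{sl}_2$ fusion rules in each index. The double braiding of $L(c,h_{r,1})$ with $L(c,h_{1,s})$ is $(-1)^{(r-1)(s-1)}$. For $B$ one gets the Deligne product of these categories~\cite{McRaeD}. The image of an intertwining operator on two $C_1$-cofinite modules is $C_1$-cofinite~\cite{MiyC1}.
\item \cite{FF,FZ} Let $Y$ be an intertwining operator without logarithms from $B_m\times M$ to $M'$. Let $\Omega\subset M$ be a finite-dimensional space of primary vectors, stable under the $L_0^b$, and let $\Omega'$ be the lowest-weight space of $M'$. Let $\ell\colon\Omega\to\Omega'$ be the component of $Y(\Phi_m,1)$. Write $h_b$ and $h'_b$ for the operators on $\Hom(\Omega,\Omega')$ given by composing with $L^b_0$ on the right and on the left. By the Ward identities, the component of each $Y(\xi,1)$, $\xi\in B_m$, is a polynomial in these operators applied to $\ell$. For $v\in\C x_b$ put
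\[
P_v=\big(h_b'-h_b-\tfrac18v^2\big)^2-\tfrac14v^2p_b^2,\qquad p_b^2:=2h_b+\tfrac14\delta_b^2 .
\]
For $m=e_a$ the singular vectors give
\begin{equation}\label{eq:null}
\begin{aligned}
&P_{x_a}\ell=P_{y_{a-1}}\ell=0,\quad (h_b'-h_b)\ell=0\ \ (b\ne a-1,a) &&\text{if }N\ge2,\\
&P_{x_1+y_1}P_{x_1-y_1}\ell=0&&\text{if }N=1.
\end{aligned}
\end{equation}
\end{enumerate}

Call $p$ and $p'$ \emph{linked} if, for each $a$, the weights $h_a(p),h_a(p')$ are equal or form a pair $h_{r,s},h_{r,-s}$. By (V1), finitely generated $B$-modules have finite length, and unlinked simple modules have no extensions. So every $B$-module is the direct sum of its \emph{blocks}, one for each linkage class. A real momentum $p$ is \emph{generic} if $2p_a\notin\Z x_a+\Z y_a$ for every $a$. Then $M(p)$ is simple, it is the only simple module in its block, and $p\cdot x_a\notin\Z+\Z t_a$, $p\cdot y_a\notin\Z+\Z t_a^{-1}$.

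Suppose that $\Omega$ in (V3) has momentum $p$, and that $M'$ is a nonzero block of the image of $B_{e_a}\times B\Omega$. Then $\ell\ne0$, and by~\eqref{eq:null} the momenta of $\Omega'$ are among
\begin{equation}\label{eq:four}
p+\tfrac12v,\qquad v=\pm x_a\pm y_{a-1}.
\end{equation}
Filtering by highest-weight modules, we see that $B_{e_a}$ maps any block into the blocks of the momenta~\eqref{eq:four}, with $p$ in the given linkage class. Note that $v^2-\beta_a^2\in\{0,8\}$, and that $\Delta_{e_a}=\frac18\beta_a^2+\frac12(k_a-2)$.

\section{The algebra \texorpdfstring{$V_\varphi$}{V}}\label{sec:alg}

\subsection{Virasoro vectors in a lattice algebra}
Let $F_\lambda$ be the Fock module of $\mathfrak h$ of \emph{charge} $\lambda$, generated by $e^\lambda$. Put
\[
U=\bigoplus_{\lambda\in Q}F_\lambda,\qquad U_\sigma=\bigoplus_{\lambda\in\sigma^++Q}F_\lambda,\qquad \widetilde U=\bigoplus_{\sigma\in(\Z/2)^N}U_\sigma .
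\]
Then $U$ is a lattice vertex algebra, with translation operator $\partial$, and $\widetilde U$ is an abelian intertwining algebra~\cite[Chapter~12]{DL}. The product $Y(e^\lambda,z)e^\mu$ begins with a nonzero multiple of $z^{\lambda\cdot\mu}e^{\lambda+\mu}$. On $Q$ we take this multiple to be $1$, as we may because all inner products in $Q$ are even.

The vectors $T_a^0=\frac1{4t_a}x_a(-1)^2\one+\frac12\delta_a(-2)\one$ are commuting Virasoro vectors of central charges $c_a$. For them $e^\lambda$ is primary of momentum $\frac12\delta-\lambda$. We grade $\widetilde U$ by $T^0=\sum_aT^0_a$. For $\gamma=\sum_aj_a\beta_a\in Q$, the weight of $e^\gamma$ is
\begin{equation}\label{eq:wt}
\sum_a(j_a-j_{a+1})^2+\sum_a(k_a-2)j_a(j_a-1).
\end{equation}
This is even and non-negative, and it vanishes only for $\gamma=0,\delta$. So in weights $0$ and $1$ the algebra $U$ is spanned by $\one$, $e^\delta$, $u(-1)\one$ and $u(-1)e^\delta$, with $u\in\mathfrak h$. For $w=u(-1)e^\delta$, skew-symmetry gives $w_{(0)}T_a^0=\big(u_a(-1)\delta(-1)-u(-1)\delta_a(-1)\big)e^\delta$. Hence
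\begin{equation}\label{eq:w}
w_{(0)}T_a^0=0\quad\Longrightarrow\quad w\in\C\,\partial e^\delta .
\end{equation}

The vector $\partial e^\delta$ is primary of weight $1$ for $T^0$, and its product with itself is regular. So, for any $\kappa\in\C$, the vector $T^0+\kappa\,\partial^2e^\delta$ is conformal, with the same central charge, $L_{-1}$ and $L_0$ as $T^0$. For this conformal vector,
\begin{equation}\label{eq:L1}
L_1\,u(-1)\one=-(u\cdot\delta)(\one+2\kappa e^\delta),\qquad L_1\,u(-1)e^\delta=0 .
\end{equation}
Invariant forms correspond to functionals on the weight-$0$ space that kill the image of $L_1$~\cite{Li}. So the simple algebra $U$ has a nondegenerate invariant form with $\langle\one,e^\delta\rangle=1$ and $\langle\one,\one\rangle=-2\kappa$.

\begin{proposition}\label{prop:frame}
There are commuting Virasoro vectors $T_a=\sum_\gamma T_a^\gamma$ in $U$, of weight $2$ and central charges $c_a$, with $T^\gamma_a\in F_\gamma$, $\gamma\in\sum_b\N\beta_b$, and $T_a^0$ as above, such that
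\[
T:=\sum_aT_a=T^0+\kappa\,\partial^2e^\delta,\qquad\kappa\ne0 .
\]
If $N\ge2$, then $T_a^{\beta_a}=e^{\beta_a}$.
\end{proposition}

\begin{proof}
For $N=1$ take $\kappa=1$. Assume $N\ge2$. For $a<b<a+N$ define the \emph{arc}
\[
\gamma_{ab}=\beta_{a+1}+\dots+\beta_b=y_a+\delta_{a+1}+\dots+\delta_{b-1}+x_b .
\]
By~\eqref{eq:wt}, a nonzero $\gamma\in\sum_b\N\beta_b$ for which $e^\gamma$ has weight at most $3$ is one of $\gamma_{ab}$, $\delta$, $\delta+\gamma_{ab}$, $2\delta$.

\emph{Step 1: existence.} We solve the commutation relations by induction on the height of $\gamma$. The vector $E=e^{\beta_a}$ is primary of weight $1$ for $T^0_{a-1}$ and for $T_a^0$, and it commutes with the other $T_b^0$. For $b=a-1,a$, with the undeformed modes, we thus have $[T^0_b{}_\lambda E]=(L^b_{-1}+\lambda)E$ and $[E_\lambda T_b^0]=(\partial+\lambda-L_{-1}^b)E$. So the relations hold in height $1$ if $T_a^{\beta_a}=E$, $T_{a-1}^{\beta_a}=-E$, and the other $T_b^{\beta_a}$ vanish.

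Suppose the relations hold below the height of $\gamma$, which is at least $2$. Let $\mathcal R$ be the sum of $N$ centreless Virasoro conformal algebras, acting on $F_\gamma$ through the $T^0_a$. By the Jacobi identity, the error in charge $\gamma$ is a $2$-cocycle of $\mathcal R$ with values in $F_\gamma$. If it is a coboundary, a choice of vectors $T_a^\gamma$ of weight $2$ removes it. Its coefficients have weight at most $3$, so only the charges listed above matter.

By~\cite[\S\S2,6]{BKV} there is an exact sequence $\widetilde H^2\to H^2(\mathcal R,F_\gamma)\to\widetilde H^3$. Here $\widetilde H^*$ is the continuous cohomology, with coefficients in $F_\gamma$, of the Lie algebra spanned by the $L_j^a$ with $j\ge-1$. It is computed by the cochains of weight $0$ for all $L_0^a$, and these form a tensor product of $N$ finite-dimensional complexes. There are three relevant kinds of factor.
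\begin{itemize}
\item If the lowest weight of the Fock factor is not an integer, the complex is zero.
\item If the lowest weight is $1$, then $H^0=0$.
\item If the charge is $\delta_a$, the factor is a Verma module generated by a vector $v$ of weight $0$. Then $H^0=0$ because $L_{-1}v\ne0$. A $1$-cocycle $f$ of weight $0$ has $f(L_j)=0$ for $j\ge1$, $f(L_{-1})\in\C L_{-1}v$ and $2f(L_0)=L_1f(L_{-1})=0$. So $H^1=0$ as well.
\end{itemize}
By the K\"unneth formula, $\widetilde H^j=0$ for $j<2(b-a)$ if $\gamma=\gamma_{ab}$, and for $j<2N$ if $\gamma=\delta$. Both bounds are at least $4$. If $\gamma=\delta+\gamma_{ab}$, the $b$th weight is $2t_b-1\notin\Z$. If $\gamma=2\delta$, the weights $\delta_a^2$ are positive with sum $2$. They are not all integers, since $\delta_a^2=1$ would give $t_a=2$. So there is no obstruction.

\emph{Step 2: the sum.} Write $T=\sum_\gamma T^\gamma$, and use $T_{(1)}T=2T$ in increasing height. For an arc $\gamma$ it gives $4T^\gamma=2T^\gamma$, so $T^\gamma=0$. In charge $\delta$ it gives $(T^\delta)_{(1)}T^0=0$. By skew-symmetry, $T^\delta=\partial w$ for some $w\in F_\delta$ of weight $1$. The charge-$\delta$ part of $T_{(1)}T_a=2T_a$ is then $w_{(0)}T^0_a=0$. So $T^\delta=\kappa\,\partial^2e^\delta$ by~\eqref{eq:w}. Since $(T^\delta)_{(1)}T^\delta=0$, the remaining charges again give $4T^\gamma=2T^\gamma$.

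\emph{Step 3: $\kappa\ne0$.} Write $T_c^{\gamma_{ab}}=\tau^c_{ab}e^{\gamma_{ab}}$, and note that $\gamma_{aj}\cdot\gamma_{jb}=-2$ for $a<j<b$. The relation $T_{c(1)}T_c=2T_c$ shows inductively that $\tau^c_{ab}=0$ unless $c\in\{a,\dots,b\}$. In charge $\gamma_{ab}$, the relations $T_{a(0)}T_b=0=T_{b(0)}T_a$ read
\begin{align*}
\tau^b_{ab}\,y_a+\tau^a_{ab}(\gamma_{ab}-x_b)+\sum_{a<j<b}\tau^a_{aj}\tau^b_{jb}\,\gamma_{aj}&=0,\\
\tau^a_{ab}\,x_b+\tau^b_{ab}(\gamma_{ab}-y_a)+\sum_{a<j<b}\tau^a_{aj}\tau^b_{jb}\,\gamma_{jb}&=0 .
\end{align*}
For $b-a\ge2$, take the component $b-1$ of the first equation and the component $a+1$ of the second. Induction on $b-a$ gives
\[
\tau^a_{ab}=-\prod_{a<j<b}\frac{t_j}{1-t_j},\qquad \tau^b_{ab}=\prod_{a<j<b}\frac1{1-t_j}.
\]

From now on $L^a_j$ denotes a mode of $T_a$. It is adjoint to $L^a_{-j}$, since $L_1T_a=0$. For $u=y_N(-1)\one$ and $u'=y_1(-1)\one$ we therefore have
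\[
\langle L^1_{-1}u,\,L^N_{-1}u'\rangle=\langle L_1^Nu,\,L^1_1u'\rangle .
\]
Suppose $\kappa=0$. The two vectors on the right have weight $0$ and are orthogonal to $\one$. They are thus multiples of the isotropic vector $\one$, and the right side vanishes.

On the left, the form pairs $F_\gamma$ with $F_{\delta-\gamma}$, and $\langle e^\gamma,e^{\delta-\gamma}\rangle=1$ for an arc $\gamma$. Neither vector has a component of charge $0$, so only pairs of complementary arcs contribute. Both arcs of a contributing pair must contain the indices $N$ and $1$, so they are $\gamma_{01}$ and $\gamma_{1N}$. The left side is therefore
\[
y_N^2\,y_1^2\,\tau^1_{01}\tau^N_{1N}+(x_N\cdot y_N)(x_1\cdot y_1)\,\tau^1_{1N}\tau^0_{01}
=4\Big(1+\frac1{t_1\cdots t_N}\Big)\prod_{1<j<N}\frac{t_j}{1-t_j}.
\]
This is nonzero, a contradiction.
\end{proof}

\subsection{The subalgebra}
We let $B$ act on $\widetilde U$ through the $T_a$, and use $T$ as conformal vector. The $T_a$ never lower the charge. So $\widetilde U$ has a filtration by $B$-submodules whose quotients are the undeformed Fock modules $F[r]:=F_{\delta/2-r^+}$, $r\in\Z^N$.

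\begin{lemma}\label{lem:lift}
For each $m\in\N^N$, the $B$-module $\widetilde U$ has exactly one submodule isomorphic to $B_m$. Its highest-weight vector can be scaled so that $\Phi_m=e^{-m^+}+(\text{terms of higher charge})$.
\end{lemma}

\begin{proof}
Put $r=m+\ee$. The block of $B_m$ has the quotient $F[r]$, which contains $B_m$ once. The kernel is filtered by the $F[r']$ with $r'_a=\pm r_a$ and $r'\ne r$. These have higher charge, and $\Hom_B(B_m,F[r'])=0$ by (V1). It remains to lift $B_m\subset F[r]$.

Let $N=1$. Then $L_0$ is semisimple, so the lowest-weight space of the block is a plane of primary eigenvectors. The operator that defines the singular vector of level $r^2$ maps this plane onto the singular line of the Verma module $F[-r]$. Its kernel generates the lift.

Let $N\ge2$. We show that every extension $0\to F[r']\to E\to B_m\to0$ splits. Write $B_m=\bigotimes_bS_b$ and $F[r']=\bigotimes_bF'_b$, and choose $a$ with $r'_a<0$. Then $\Hom(S_b,F'_b)=0$ for both $b=a-1$ and $b=a$. Restrict to the $a$th Virasoro algebra, one generalised eigenspace of $L_0-L_0^a$ at a time. The connecting map
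\[
\Hom(S_a,B_m)=\bigotimes_{b\ne a}S_b\longrightarrow\Ext^1(S_a,F'_a)\otimes\bigotimes_{b\ne a}F'_b
\]
commutes with the Virasoro algebra of index $a-1$, so it vanishes. Hence $\Hom(S_a,E)\to\Hom(S_a,B_m)$ is bijective, and $S_a\otimes\Hom(S_a,E)\to E$ is a splitting.
\end{proof}

\begin{definition}
Inside $\widetilde U$, put $J_\sigma=\bigoplus_{m\equiv\sigma\ (2)}B_m$, $\widetilde V=\bigoplus_\sigma J_\sigma$ and $V=V_\varphi=J_0$.
\end{definition}

By (V2), the product of $B_m$ and $B_{m'}$ is a sum of simple $C_1$-cofinite modules. Each of these embeds in some $F[r]$, so by (V1) it is some $B_{m''}$. Thus $\widetilde V$ is a subalgebra of $\widetilde U$, and $V$ is a conformal subalgebra of $U$. The fusion rules give $|m_a-m_a'|\le m_a''\le m_a+m_a'$ and $m''\equiv m+m'\pmod 2$. Comparing the terms of lowest charge, we get
\begin{equation}\label{eq:lead}
Y(\Phi_m,z)\Phi_{m'}\equiv C\,z^{m^{\mathsf T}Km'/2}\big(\Phi_{m+m'}+O(z)\big)\quad\text{modulo}\ \bigoplus_{m''<m+m'}B_{m''},\qquad C\neq0 .
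\end{equation}
In particular the $B_{e_a}$ generate $\widetilde V$ over $B$.

\subsection{Four-point functions and Zhu's algebra}

\begin{definition}
An \emph{extended module} is a sum $\widetilde M=\bigoplus_{\sigma\in(\Z/2)^N}M^\sigma$ of $V$-modules, together with intertwining operators $Y$ from $J_\sigma\times M^{\sigma'}$ to $M^{\sigma+\sigma'}$ that extend the action of $V$ and satisfy the following conditions.
\begin{enumerate}[label=(E\arabic*)]
\item Each of them has no logarithms, and its powers of $z$ lie in a single class of $\frac12\Z/\Z$.
\item The matrix elements of $Y(\xi,z)Y(\xi',w)$, $Y(\xi',w)Y(\xi,z)$ and $Y(Y(\xi,z-w)\xi',w)$ converge in their usual domains. Up to nonzero constants that depend only on the sectors, they are branches of one multivalued analytic function on $zw(z-w)\ne0$.
\end{enumerate}
\end{definition}

Both $\widetilde U$ and $\widetilde V$ are extended modules. By (E2) and~\eqref{eq:lead}, a graded $B$-submodule that is stable under all $B_{e_a}$ is stable under $\widetilde V$.

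\begin{lemma}\label{lem:deg}
Let $u\in M^\sigma$ have real weight $h$, and let $u'$ be a functional on the same weight space. Suppose that all coefficients of $Y(\Phi_m,z)u$ have weight at least $h+e$. Then
\[
\langle u',Y(\Phi_m,1)Y(\Phi_m,w)u\rangle=w^{\theta}(1-w)^{-2\Delta_m}P(w),
\]
where $P$ is a polynomial of degree at most $2(\Delta_m-e)$, and $\theta$ depends only on $M^\sigma$, $m$ and $e$.
\end{lemma}

\begin{proof}
Let $\theta$ be the least number $\ge e-\Delta_m$ in the class given by (E1). By (E2), the function $P$ defined by the formula is holomorphic at $0$ and at $1$, so it is entire. The expansion in the opposite order shows that the left side is $O(w^{-e-\Delta_m})$ at infinity. So $P$ is a polynomial of degree at most $\Delta_m-e-\theta\le2(\Delta_m-e)$.
\end{proof}

Write $o(v)$ for the weight-preserving mode of $v\in V$. These modes give the action of Zhu's algebra on the lowest-weight space of a module, and a simple module is determined by that action~\cite{Zhu}.

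\begin{lemma}\label{lem:top}
Suppose that $\widetilde M$ has real weights and that its least weight occurs in $M^\sigma$. On the lowest-weight space of $M^\sigma$, every $o(v)$ acts as a polynomial in $L_0^1,\dots,L_0^N$.
\end{lemma}

\begin{proof}
Let $m\ne0$, and write $Y(\Phi_m,z)\Phi_m=\sum_{j\ge0}v_jz^{j-2\Delta_m}$ with $v_j\in V$ of weight $j$. By (E2) and Lemma~\ref{lem:deg} with $e=0$, the series
\[
w^{-\theta}\sum_j(1-w)^jw^{-j}\,o(v_j)
\]
is a polynomial in $w$ of degree at most $2\Delta_m$. Since $\Delta_{2m}-2\Delta_m=\frac12m^{\mathsf T}Km>0$, its coefficient of $(1-w)^{\Delta_{2m}}$ vanishes. Thus
\begin{equation}\label{eq:zhu}
o(v_{\Delta_{2m}})\in\operatorname{span}\{o(v_j):j<\Delta_{2m}\}.
\end{equation}
By~\eqref{eq:lead}, this expresses $o(\Phi_{2m})$ through the modes of vectors in the $B_{m'}$ with $m'<2m$. The claim follows by induction on $m$, using (V3) for descendants.
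\end{proof}

\begin{lemma}\label{lem:norm}
We have $Y(\psi_a,z)\psi_a=\mathcal N_a\,z^{-2\Delta_{e_a}}\one+\cdots$ with $\mathcal N_a\ne0$. Consequently, in any extended module, $\langle u',Y(\psi_a,1)Y(\psi_a,w)u\rangle\ne0$ whenever $\langle u',u\rangle\ne0$.
\end{lemma}

\begin{proof}
The least weight of $\widetilde U$ is attained only on the line of $u_0=e^{\delta/2}$. Let $u_0'$ be the dual functional. Suppose $\mathcal N_a=0$. Then the product of $B_{e_a}$ with itself lies in $B_{2e_a}$, and~\eqref{eq:zhu} gives $o(\Phi_{2e_a})u_0=0$. Let $W$ be the span of the coefficients of the $Y(\xi,w)u_0$, $\xi\in B_{e_a}$. By (V3) and (E2), $\langle u_0',Y(\psi_a,z)W\rangle=0$. The space $W$ is stable under the $L^b_j$ with $j\ge0$.

If $N=1$, then $W$ contains a vector of weight $1$ with charge-$0$ part $\delta(-1)\one$. By~\eqref{eq:L1}, it contains $u_2=\one+2\kappa e^\delta$. Now $\langle u_0',Y(\psi_1,z)\one\rangle=0$ because $u_0$ has negative weight, whereas $\langle u_0',Y(\psi_1,z)e^\delta\rangle\ne0$. As $\kappa\ne0$, this is a contradiction.

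If $N\ge2$, then $W$ contains a homogeneous vector $u_1=e^{(\delta-\beta_a)/2}+(\text{higher charges})$. The vectors $e^{(\delta\pm\beta_a)/2}$ have opposite momenta, and so the same undeformed weights. Since $T_a^{\beta_a}=e^{\beta_a}$, the vector $u_2=(L_0^a-h_a(\beta_a/2))u_1$ has no component of charge $(\delta-\beta_a)/2$, and its component of charge $(\delta+\beta_a)/2$ is a nonzero multiple of $e^{(\delta+\beta_a)/2}$. By charge conservation, only this component contributes to $\langle u_0',Y(\psi_a,z)u_2\rangle$. So this matrix element is nonzero, again a contradiction.

The last assertion follows from (E2), by taking the leading term at $w=1$.
\end{proof}

The next lemma shows that a nonzero algebraic four-point function needs more than one intermediate channel. The factorisation used for $N=1$ goes back to Dotsenko--Fateev~\cite{DF}.

\begin{lemma}\label{lem:mono}
Let $p$ be generic, or let $p=r^+$ with $r\ge\ee$ integral and $r_a\ge2$. Let $p'$ be one of the momenta~\eqref{eq:four}. Let $Y'$ and $Y''$ be nonzero intertwining operators from $B_{e_a}\times L(p)$ to $L(p')$ and from $B_{e_a}\times L(p')$ to $L(p)$. Let $u$ and $u'$ be the highest-weight vectors of $L(p)$ and of its dual. Then continuation round $w=1$ does not act by a common scalar on the functions
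\[
f_{\xi,\xi'}(w)=\langle u',Y''(\xi,1)Y'(\xi',w)u\rangle,\qquad\xi,\xi'\in B_{e_a}.
\]
\end{lemma}

\begin{proof}
For one Virasoro algebra, the four-point functions with two fields of weight $h_{2,1}$ satisfy a hypergeometric equation. Its exponents at $0$, $1$ and $\infty$ are
\[
\tfrac12(1-t\pm p\cdot x);\qquad 1-\tfrac32t,\ \tfrac12t;\qquad \tfrac12(2t-1\pm p\cdot x).
\]
Suppose that none of $p\cdot x$, $p\cdot x\pm t$ is an integer, as holds under our hypotheses. Then no sum of three exponents, one from each point, is an integer. So the monodromy is irreducible. Write the monodromy round $1$ in the Frobenius basis at $0$, and let $\mu_x(p)$ be the product of its off-diagonal entries. It is nonzero, and continuous in $p$. Define $\mu_y(p)$ likewise from $h_{1,2}$.

If $N\ge2$, then $f_{\psi_a,\psi_a}$ is a product over the tensor factors, and its $a$th factor $g$ is a Frobenius solution. Moreover $f_{\psi_a,L^a_{-1}\psi_a}/f_{\psi_a,\psi_a}=g'/g$. A common scalar would make $g$ an eigenvector of the monodromy round $1$, contrary to $\mu_x(p)\ne0$.

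Let $N=1$. The four normalised functions $f_{\psi_1,\psi_1}$, one for each $v$ in~\eqref{eq:four}, have distinct leading exponents. They form a basis of solutions of the fourth-order Fuchsian equation given by the singular vector of $\psi_1$. Let $(A_{v,v'})$ be the monodromy round $1$ in this basis. It suffices to show that
\begin{equation}\label{eq:kron}
A_{v,-v}A_{-v,v}=\mu_x(p)\mu_y(p).
\end{equation}
If $p=\frac12(rx+sy)$ with integers $r,s\ge2$, then $A$ represents the double braiding of two copies of $L(c,h_{2,2})=L(c,h_{2,1})\boxtimes L(c,h_{1,2})$. By (V2) it is the Kronecker product of the two hypergeometric monodromy matrices, up to conjugation by a diagonal matrix. This gives~\eqref{eq:kron}.

A generic $p$ is a limit of such momenta with $r,s\to\infty$, because $x/y$ is negative and irrational. Each Frobenius coefficient converges: it is computed from a Gram matrix of fixed level, which is invertible at the limit. The coefficients of the differential equation are continuous in $p$, and its recursion bounds the high Frobenius coefficients uniformly. So the four solutions converge, and hence so does $A$. Thus~\eqref{eq:kron} passes to the limit.
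\end{proof}

\subsection{Simplicity}

\begin{theorem}\label{thm:exist}
The algebra $\widetilde V$ is simple, and each $J_\sigma$ is a simple $V$-module. The algebra $V$ is a simple self-dual vertex operator algebra of CFT type and central charge $\#L-6\#R$, with no vectors of weight $1$. For $N=1$ it is isomorphic to the algebra $V_k$ of~\cite[Theorem~3.1]{Ev}.
\end{theorem}

\begin{proof}
\emph{Simplicity.} By~\eqref{eq:lead}, the product $B_{e_a}\times B_m\to B_{m+e_a}$ is nonzero. Suppose that the product $B_{e_a}\times B_{m+e_a}\to B_m$ vanishes, and let $\Phi_m'$ be the functional dual to $\Phi_m$. The functions $\langle\Phi_m',Y(\xi,1)Y(\xi',w)\Phi_m\rangle$, $\xi,\xi'\in B_{e_a}$, are not all zero by Lemma~\ref{lem:norm}. Their only possible intermediate channel is $B_{m-e_a}$, so $m_a\ge1$. By (E2) their monodromy round $1$ is a common scalar. This contradicts Lemma~\ref{lem:mono}.

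So each $B_m$ generates $\widetilde V$ as an ideal. A nonzero $V$-submodule $I\subset J_\sigma$ contains some $B_m$, and $\widetilde V\cdot I$ is an ideal by (E2). Its component in $J_\sigma$ is $I$, so $I=J_\sigma$. The assertions on the grading follow from~\eqref{eq:wt}, and self-duality follows from $\langle\one,\one\rangle\ne0$. The central charge is $13N-6\sum_ak_a=\#L-6\#R$.

\emph{Comparison for $N=1$.} Let $\mathcal A$ and $\mathcal A'$ be generated by the $L(c,h_{r,1})$ and by the $L(c,h_{1,r})$ with $r$ odd. Then $\mathcal A\simeq\mathrm{SO}(3)_q$ with $q$ not a root of unity; see the proof of~\cite[Theorem~3.1]{Ev}. Both $V$ and $V_k$ are simple commutative algebra structures on $\bigoplus_rL(c,h_{r,1})\boxtimes L(c,h_{1,r})$. An algebra structure on this object amounts to a lax tensor structure on the functor $L(c,h_{r,1})\mapsto L(c,h_{1,r})$. For a simple commutative algebra this functor is a tensor equivalence $\mathcal A\to\mathcal A'$~\cite[\S4]{CKM}. So the two structures differ by an autoequivalence of $\mathrm{SO}(3)_q$ that fixes the objects.

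The category $\mathrm{SO}(3)_q$ is generated by the cup, cap and trivalent vertex of its spin-$1$ object~\cite[\S4]{MPS}. The autoequivalence multiplies the vertex by a scalar $\mu$. The bigon and zigzag relations force it to multiply the cap by $\mu^2$ and the cup by $\mu^{-2}$. Rescaling the spin-$1$ object therefore gives a tensor isomorphism with the identity, and hence $V\cong V_k$.
\end{proof}

\begin{remark}
It is shown in~\cite[\S10.4]{Ev} that the shifted lattice algebra contains no copy of $V_{11}$. That statement concerns the conformal vector with $\kappa=0$.
\end{remark}

\section{Characters}\label{sec:chars}

Ordinary characters need not separate the simple modules. We therefore record the class $[M]$ of a module in the completed Grothendieck group of $B$, as a formal sum of the $[M(p)]$. The class determines the trace functions $\operatorname{tr}_Mo(u)\,e^{2\pi i\tau(L_0-c/24)}$, $u\in B$. Conversely these functions determine the class. Indeed, on the highest-weight vectors of least weight in a formal sum, the $o(u)$ give all polynomials in the $h_a(p)$. For $\mu\in D^\epsilon$ put
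\[
\Theta^\epsilon_\mu=\Theta^\epsilon_{-\mu}=\sum_{p\in\mu+Q^\epsilon}[M(p)].
\]

\begin{lemma}\label{lem:chars}
\begin{enumerate}
\item With $r=\ee+\sigma$, we have $[U_\sigma]=\Theta^+_{r^+}$ and $[J_\sigma]=\frac12(\Theta^+_{r^+}-\Theta^-_{r^-})$.
\item The classes $\Theta^\epsilon_\mu$, for $\epsilon=\pm$ and $\mu\in D^\epsilon/\{\pm1\}$, are linearly independent.
\item Under Zhu's action of $\tau\mapsto-1/\tau$ on trace functions,
\[
\Theta_\mu^\epsilon\longmapsto|D^\epsilon|^{-1/2}\sum_{\mu'\in D^\epsilon}e^{-2\pi i\mu\cdot\mu'}\Theta^\epsilon_{\mu'} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first formula comes from the Fock filtration. For the second, let $s=m+\ee$. By (V1), $[B_m]$ is the sum over signs $\epsilon_a$ of $\prod_a\epsilon_a$ times the Verma class with weights $h_{s_a,\epsilon_as_{a+1}}$. Each of these classes occurs twice in $\Theta^\epsilon_{r^\epsilon}$, where $\epsilon=\prod_a\epsilon_a$. The other terms of the two theta series have some coordinate equal to $0$, and they cancel in the difference.

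(2) Each coset contains a point $p=r^\epsilon$ with all $r_a\ne0$. Among rational pairs, $M(p)$ determines each $(r_a,r_{a+1})$ up to sign. So it determines $\epsilon=r_{N+1}/r_1$ and $\pm p$. Hence $[M(p)]$ occurs in only one of the listed classes.

(3) We may replace $M(p)$ by the undeformed Fock module $F_{p+\delta/2}$, and identify this with $F_p$. On the cylinder, the field of $T_a^0-c_a/24$ then equals the field of $\frac1{4t_a}x_a[-1]^2\one+\frac12\delta_a[-2]\one$. Here the square brackets are Zhu's, for the \emph{unshifted} conformal vector of the Heisenberg algebra. Both vectors have square-bracket weight $2$. Operator products of cylinder fields are given by the square-bracket structure, so the identification extends to all $u\in B$ and preserves weights. The trace functions of $\Theta_\mu^\epsilon$ are thus trace functions of the module $\mu+Q^\epsilon$ of the ordinary lattice algebra of $Q^\epsilon$. These transform as stated~\cite{Zhu}.
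\end{proof}

\section{\texorpdfstring{$C_2$}{C2}-cofiniteness}\label{sec:c2}

We use Miyamoto's theorem~\cite{Miy}: the fixed points of a finite solvable group acting on a simple $C_2$-cofinite vertex operator algebra of CFT type are $C_2$-cofinite.

\begin{theorem}\label{thm:c2}
The algebra $V$ is $C_2$-cofinite.
\end{theorem}

\begin{proof}
\emph{Step 1: an auxiliary algebra.} Take a large integer $l$ and vectors $\alpha_1,\dots,\alpha_N$, orthogonal to $\mathfrak h$, with Gram matrix $2lI-\frac12K$. The lattice spanned by $Q$ and the $\frac12\beta_a+\alpha_a$ is even and positive definite. Put $\Gamma=\bigoplus_a2\Z\alpha_a$, and let $W_\sigma$ be the module of the lattice algebra $W_0$ of $\Gamma$ attached to the coset of $\sum_a\sigma_a\alpha_a$. The vertex algebra of the larger lattice is $\bigoplus_\sigma U_\sigma\otimes W_\sigma$. It has the subalgebra
\[
\widehat V=\bigoplus_\sigma J_\sigma\otimes W_\sigma=\bigoplus_m\widehat B_m,\qquad \widehat B_m=B_m\otimes W_m,
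\]
which is simple by Theorem~\ref{thm:exist}. Shift the conformal vector of $W_0$ by $\zeta(-2)\one$, where $\zeta\cdot\alpha_a=\frac12(k_a-2)$. Then $\widehat V$ has integral weights, and for large $l$ it is of CFT type. The characters of $(\Z/2)^N$ act on it, with fixed points $V\otimes W_0$. By Miyamoto's theorem it suffices to show that $\widehat R=\widehat V/C_2(\widehat V)$ is finite-dimensional.

\emph{Step 2: $\widehat R$ is a finite module over $\C[T_1,\dots,T_N]$.} The $W_\sigma$ are $C_2$-cofinite, and the singular vectors of $B_m$ are monic in the $L^b_{-1}$. So the image of each $\widehat B_m$ is a finite module. We show that $\widehat B_m$ lies in
\[
C_m=C_2(\widehat V)+\sum_{m'<m}\widehat B_{m'}
\]
for all but finitely many $m$. The space $C_m$ is stable under the Virasoro and Heisenberg creation operators. So it suffices to show that $\Phi_m\otimes e^\alpha\in C_m$ for those $\alpha$ in a fixed finite set that lie in the coset of $m$. Suppose $m_a>0$. By~\eqref{eq:lead}, this vector is, up to a scalar and lower terms, the coefficient of $z^j$ in
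\[
Y(\psi_a\otimes e^{\alpha_a},z)(\Phi_{m-e_a}\otimes e^{\alpha-\alpha_a}),\qquad j=\tfrac12e_a^{\mathsf T}K(m-e_a)+\alpha_a\cdot(\alpha-\alpha_a).
\]
That coefficient lies in $C_2(\widehat V)$ if $j\ge1$. Since $K$ is positive definite, $\max\{(Km)_a:m_a>0\}$ tends to infinity with $m$. This proves the claim.

\emph{Step 3: the $T_a$ are nilpotent.} Let $\chi\colon\widehat R\to\C$ be an algebra homomorphism, and put $\lambda_b=\chi(T_b)$. It kills the vectors of positive weight in $W_0$, since these are nilpotent. Apply $\chi$ to the product of $\xi\otimes e^{\alpha_a}$ and $\xi'\otimes e^{-\alpha_a}$, where $\xi,\xi'\in B_{e_a}$. This gives
\[
\chi\big(Y(\xi,z)\xi'\big)\in z^{\alpha_a^2}\,\C[z^{-1}].
\]
By Lemma~\ref{lem:norm} these series are not all zero. Let $z^j$ be the highest power that occurs for any $\xi,\xi'$, and let $g(\xi,\xi')$ be its coefficient. Then $g(L_{-1}\xi,\xi')=0$. For $s\ge2$ we have
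\[
Y(L^b_{-s}\xi,z)=\sum_{i\ge0}\binom{1-s}i\Big((-z)^iL^b_{-s-i}Y(\xi,z)-(-z)^{1-s-i}Y(\xi,z)L^b_{i-1}\Big),
\]
and the second terms contribute only powers below $z^j$. So $g(L^b_{-2}\xi,\xi')=\lambda_bg(\xi,\xi')$, and $g(L^b_{-s}\xi,\xi')=0$ for $s\ge3$. Hence the singular vectors of $B_{e_a}$, read as commutative polynomials with $L^b_{-s}=0$ for $s\ge3$, have a common zero at which $L_{-2}^b=\lambda_b$ and $\sum_bL^b_{-1}=0$.

For $N\ge2$ these polynomials are $(L^a_{-1})^2-t_aL^a_{-2}$, $(L_{-1}^{a-1})^2-t_{a-1}^{-1}L_{-2}^{a-1}$ and the remaining $L^b_{-1}$. So $t_a\lambda_a=\lambda_{a-1}/t_{a-1}$ for every $a$. As $\prod_at_a^2\ne1$, all $\lambda_a$ vanish. For $N=1$ the polynomial is $(L_{-1}^2-(k-2)L_{-2})(L_{-1}^2-(k+2)L_{-2})$~\cite{FF}, so again $\lambda_1=0$. By the Nullstellensatz the $T_a$ are nilpotent in $\widehat R$, and Step~2 completes the proof.
\end{proof}

\section{Rationality, simple modules and modular data}\label{sec:rat}

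\subsection{Simple currents and momenta}
By Theorem~\ref{thm:c2}, all $V$-modules have finite length and form a braided tensor category $\Rep V$~\cite{Huang09}, and every weak module is a sum of such modules~\cite{Miy04}. The homogeneous components of a simple abelian intertwining algebra are simple currents whenever they lie in such a category, and their products induce the fusion isomorphisms~\cite{McRaeO}. So $J_\sigma\boxtimes J_{\sigma'}\cong J_{\sigma+\sigma'}$. The double braiding of $J_\sigma$ with $J_{\sigma'}$ is $(-1)^{\sigma^{\mathsf T}K\sigma'}$, by~\eqref{eq:lead}.

The double braidings with the $J_\sigma$ define an action of $(\Z/2)^N$ on every module, which splits it into eigenspaces. Let $M$ be such an eigenspace. Then the modules $M^\sigma=J_\sigma\boxtimes M$ form an extended module: (E1) holds because the monodromies are signs, and (E2) is the associativity and commutativity of intertwining operators. Define the \emph{parity} $d\in(\Z/2)^N$ of $M$ by requiring that the powers of $z$ in $Y(\psi_a,z)$ on $M$ lie in $\frac12(d_a+k_a)+\Z$. Then $M^\sigma$ has parity $d+K\sigma$.

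For $v$ as in~\eqref{eq:four}, we have $h(p+\frac12v)-h(p)-\Delta_{e_a}\equiv\frac12(p\cdot v+k_a)\pmod\Z$. So $\psi_a$ can take the momentum $p$ in $M$ to $p+\frac12v$ only if
\begin{equation}\label{eq:par}
p\cdot v\in d_a+2\Z .
\end{equation}

\begin{lemma}\label{lem:mom}
Every nonzero block of $M$ contains a momentum $p=r^\epsilon\in(Q^\epsilon)^*$ with $p\cdot\beta^\epsilon_a\equiv d_a\pmod2$ for all $a$. Either $p$ is generic or $r\in\Z^N$. In particular all weights are real.
\end{lemma}

\begin{proof}
Take a primary eigenvector $u$ in the block, of momentum $p$. By Lemma~\ref{lem:norm}, $Y(\psi_a,z)u\ne0$. So for each $a$ some $v$ satisfies~\eqref{eq:par}. Changing the signs of $p_2,\dots,p_N$ in turn, we may take $v=\beta_a$ for $a\ne1$ and $v=\beta_1^\epsilon$ for $a=1$. Then $p=r^\epsilon$ with $r$ rational and $k_ar_a-r_{a-1}-r_{a+1}\in\Z$, where $r_{a+N}=\epsilon r_a$. If $p$ is not generic, two consecutive $r_a$ are integers, and then all are.
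\end{proof}

\subsection{Generic modules}

\begin{proposition}\label{prop:gen}
Let $M$ have parity $d$, and let $\mu\in(Q^\epsilon)^*$ be generic with $\mu\cdot\beta_a^\epsilon\equiv d_a\pmod2$. The blocks of $M$ with momenta in $\mu+Q^\epsilon$ form a semisimple submodule. Its simple summands have class $\Theta^\epsilon_\mu$. Up to isomorphism, there is at most one simple module with this class and parity.
\end{proposition}

\begin{proof}
For $p=\mu+j^\epsilon$ with $j\in\Z^N$, let $E_p$ be the block of $p$ in $M^{j\bmod2}$, and let $\Omega_p$ be its lowest-weight space. Distinct generic points of one coset of $Q^\epsilon$ never differ only by signs, so these blocks are distinct. As $p\cdot y_{a-1}\notin\Z$, only $v=\pm\beta_a^\epsilon$ satisfy~\eqref{eq:par}. So $B_{e_a}$ maps $E_p$ into the two blocks $E_{p\pm\beta_a^\epsilon/2}$, and $\bigoplus_pE_p$ is stable under $\widetilde V$. We may therefore assume that it is all of $\widetilde M$. Let $\ell_\pm\colon\Omega_p\to\Omega_{p\pm\beta^\epsilon_a/2}$ be the maps of (V3).

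\emph{Step 1: the $L_0^b$ are scalars on $\Omega_p$.} Since all $p_b\ne0$, we can write $L_0^b=h_b(p+\vartheta)$ on $\Omega_p$, where the components of $\vartheta$ are commuting nilpotent operators. Then
\[
P_v=\big(h_b'-h_b(p+\vartheta+\tfrac12v)\big)\big(h'_b-h_b(p+\vartheta-\tfrac12v)\big).
\]
As $p$ is generic, all but one of the linear factors in each relation~\eqref{eq:null} are invertible. So $h_b'\ell_\pm=h_b(p+\vartheta\pm\frac12\beta^\epsilon_a)\ell_\pm$ for every $b$. Sum over $b$. Since there are no logarithms, $L_0\ell_\pm-\ell_\pm L_0$ is a scalar multiple of $\ell_\pm$. Hence $\ell_\pm\circ(\vartheta\cdot\beta_a^\epsilon)=0$.

Both maps $\ell_\pm$ thus vanish on $(\vartheta\cdot\beta^\epsilon_a)\Omega_p$, so $Y(\psi_a,z)$ does too. By Lemma~\ref{lem:norm} that space is zero. The $\beta_a^\epsilon$ are a basis of $\mathfrak h$, so $\vartheta=0$. Therefore $E_p\cong\Omega_p\otimes M(p)$.

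\emph{Step 2: $\dim\Omega_p$ is independent of $p$.} Suppose that $\ell_+$ or $\ell_-$ kills a vector $u\ne0$. Choose $u'\in\Omega_p^*$ with $\langle u',u\rangle\neq0$. The functions $\langle u',Y(\xi,1)Y(\xi',w)u\rangle$ are not all zero, they have a single intermediate channel, and their monodromy is scalar. This contradicts Lemma~\ref{lem:mono}. So all the maps $\ell_\pm$ are injective, which proves the claim.

\emph{Step 3: semisimplicity.} Fusion with $J_\sigma$ is an equivalence, so we may assume that $\mu$ has least length in $\mu+\frac12Q^\epsilon$. By Lemma~\ref{lem:top} and Step~1, Zhu's algebra acts on $\Omega_\mu$ by scalars. So each nonzero vector of $\Omega_\mu$ generates a submodule in which $\Omega_\mu$ is one-dimensional. By Step~2 this submodule has class $\Theta^\epsilon_\mu$, and it is simple. These submodules span $M$, because the quotient by their sum has $\Omega_\mu=0$. They are mutually isomorphic, since Zhu's algebra acts on their lowest-weight spaces by the same character. Applied to a direct sum of two simple modules, this also gives the uniqueness.
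\end{proof}

\subsection{Special modules}
The remaining blocks in Lemma~\ref{lem:mom} are called \emph{special}. They are indexed by $r\in\N^N$, and the momenta in the block $r$ are
\begin{equation}\label{eq:sp}
p=\tfrac12\sum_b(r_bx_b+\epsilon_br_{b+1}y_b),\qquad\epsilon_b=\pm1,\quad r_{N+1}=r_1 .
\end{equation}
By~\eqref{eq:four} and Lemma~\ref{lem:mom}, $B_{e_a}$ maps the block $r$ into the blocks $r\pm e_a$. So, for each class in $(\Z/2)^N$, the special blocks of $M$ with $r$ in that class form a submodule. A module is \emph{special} if all its blocks are.

\begin{lemma}\label{lem:min}
Let $r$ be minimal among the special blocks of $\widetilde M$. Then either $r=0$, or $r=\ee$ and the lowest-weight space of the block has momentum $\frac12\delta$.
\end{lemma}

\begin{proof}
Suppose $r\ne0$. Let $u$ be an eigenvector of lowest weight in the block, of momentum~\eqref{eq:sp}, and choose $a$ with $r_a$ maximal. The block $r-e_a$ is absent. So the coefficients of $Y(\psi_a,z)u$ have weight at least $h(p+\frac12v)$, where $v=x_a+\epsilon_{a-1}y_{a-1}$. Lemmas~\ref{lem:deg} and~\ref{lem:norm} give $h(p+\frac12v)-h(p)\le\Delta_{e_a}$. Since $v^2\ge\beta_a^2$, this implies $p\cdot v\le k_a-2$, that is,
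\[
k_a(r_a-1)\le\epsilon_{a-1}r_{a-1}+\epsilon_ar_{a+1}-2 .
\]
The right side is at most $2(r_a-1)$. So $r_{a\pm1}=r_a$, both signs are $+$, and $(k_a-2)(r_a-1)=0$. Repeat this round the cycle. As some $k_a>2$, we get $r=\ee$ with all signs $+$.
\end{proof}

\begin{proposition}\label{prop:sp}
We have $U=V\oplus X$, with $X$ simple and not isomorphic to $V$. The simple special modules are the $2^{N+1}$ modules $J_\sigma$ and $J_\sigma\boxtimes X$, and $U_\sigma\cong J_\sigma\oplus(J_\sigma\boxtimes X)$. Every special module is semisimple.
\end{proposition}

\begin{proof}
\emph{Step 1: the simple modules.} Let $M$ be simple and special. Suppose first that the block $0$ occurs in some $M^\sigma$. Its lowest weight $h(0)$ is the least possible, and $M^\sigma$ has parity $0$ by~\eqref{eq:par}. Lemma~\ref{lem:top}, applied to the direct sum of two such simple modules, shows that they are isomorphic. One such module $X'$ exists, and it occurs exactly once in a composition series of $U_\ee$, since $e^{\delta/2}$ spans the space of weight $h(0)$.

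Otherwise, by Lemma~\ref{lem:min}, all blocks satisfy $r\ge\ee$. Then all weights are non-negative, and the weight $0$ occurs in some $M^\sigma$, with momentum $\frac12\delta$. As $\frac12\delta\cdot(x_a-y_{a-1})=2t_a-k_a$ is irrational, $M^\sigma$ has the parity of $V$. Lemma~\ref{lem:top}, applied to $M^\sigma\oplus V$, gives $M^\sigma\cong V$.

Put $X=J_\ee\boxtimes X'$. It is not isomorphic to $V$, because $J_\ee$ has no block $0$. The blocks of $J_\sigma$ and of $J_\sigma\boxtimes X$ satisfy $r\equiv\ee+\sigma\pmod 2$. So the listed modules are distinct, and $X$ is self-dual.

\emph{Step 2: the decomposition of $U$.} The image of the product $J_\sigma\boxtimes U_{\sigma'}\to U_{\sigma+\sigma'}$ is a $U$-submodule by locality, so this map is onto. Hence all $U_\sigma$ have the same length, and the maps are isomorphisms. So $X$ occurs once in $U$. The other composition factors are copies of $V$. There are at most two of them, since the weight-$0$ space of $U$ has dimension $2$.

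The form of $U$ is nondegenerate on $V$, so $U=V\oplus V^\perp$ with $V^\perp$ self-dual. If $V^\perp$ had the two factors $V$ and $X$, self-duality would make it split. Then $\partial$ would kill the whole weight-$0$ space, whereas $\partial e^\delta\ne0$. Hence $V^\perp\cong X$.

\emph{Step 3: extensions involving $V$.} After fusion with some $J_\sigma$, we need only consider extensions among $V$ and $X$. Let $0\to M'\to E\to V\to0$ be exact, and lift $\one$ to a vector $u\in E$ of weight $0$. The sequence splits if we can arrange that $L_{-1}u=0$~\cite{Li}. For $M'=V$ this is automatic, as $V$ has no vectors of weight $1$.

For $M'=X$, regard $w=L_{-1}u$ as a vector of $U$. For $v\in V$, skew-symmetry gives $Y(w,z)v=\partial_z\big(e^{zL_{-1}}Y(v,-z)u\big)$, and so $w_{(0)}v=0$. Write $w=\alpha(-1)\one+\alpha'(-1)e^\delta$. The term of lowest charge in $w_{(0)}\Phi_{2e_a}$ gives $\alpha\cdot\beta_a=0$, so $\alpha=0$. The term of charge $\delta$ in $w_{(0)}T_a$ then gives $w\in\C\partial e^\delta$, by~\eqref{eq:w}. Thus $w\in L_{-1}X$, and we can correct $u$. Taking duals gives $\Ext^1(X,V)=0$ as well.

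\emph{Step 4: self-extensions of $X$.} It is equivalent to consider a self-extension $E$ of $X'$. Let $\Omega$ be its lowest-weight space, and $\Omega_1\subset\Omega$ the line in the submodule. The operators $p_b^2$ of (V3) are nilpotent and map $\Omega$ into $\Omega_1$. Let $\ell$ be the map of (V3) from $\Omega$ into the block $e_a$, whose least possible weight is $h(\frac12\beta_a)$. This weight is attained and $\ell(\Omega_1)\ne0$, because $Y(\psi_a,z)e^{\delta/2}$ contains $e^{(\delta-\beta_a)/2}$ in $\widetilde U$. The absence of logarithms gives $\sum_b(h_b'-h_b)\ell=\frac18\beta_a^2\,\ell$.

For $N\ge2$, the relations~\eqref{eq:null} now give $\ell\circ(t_ap_a^2-t_{a-1}^{-1}p_{a-1}^2)=0$. So $t_ap_a^2=t_{a-1}^{-1}p_{a-1}^2$ for every $a$, and all $p_a^2$ vanish. For $N=1$, the operator $P_{x_1-y_1}$ is invertible, and $P_{x_1+y_1}\ell=0$ gives $p_1^2=0$. In both cases Zhu's algebra acts on $\Omega$ by scalars, by Lemma~\ref{lem:top}. A vector of $\Omega$ outside $\Omega_1$ then generates a complement to the submodule.
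\end{proof}

\subsection{Results}
For $r\in(\Z/2)^N$ put $X_r^-=J_{r+\ee}$ and $X_r^+=J_{r+\ee}\boxtimes X$. Put $s_\pm=|D^\pm|^{-1/2}$.

\begin{theorem}\label{thm:mod}
For every hyperbolic word $\varphi$, the algebra $V_\varphi$ is strongly rational, with effective central charge $N$. It has exactly $2^N(n+3)$ simple modules:
\begin{itemize}
\item the modules $X^\eta_r$, for $\eta=\pm$ and $r\in(\Z/2)^N$, of class $\frac12(\Theta^+_{r^+}+\eta\,\Theta^-_{r^-})$ and twist $e^{2\pi ih(r^+)}$;
\item one module $M^\epsilon_\mu$ for each $\epsilon=\pm$ and each $\mu\in D^\epsilon/\{\pm1\}$ with $2\mu\ne0$, of class $\Theta_\mu^\epsilon$ and twist $e^{2\pi ih(\mu)}$.
\end{itemize}
The $S$-matrix is symmetric, with entries
\begin{gather*}
S(X^\eta_r,X^{\eta'}_{r'})=\tfrac12(-1)^{r^{\mathsf T}Kr'}(s_++\eta\eta's_-),\\
S(X_r^\eta,M^+_\mu)=s_+e^{2\pi i\,r^+\cdot\mu},\qquad S(X_r^\eta,M^-_\mu)=\eta\,s_-e^{2\pi i\,r^-\cdot\mu},\\
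S(M^\epsilon_\mu,M^\epsilon_{\mu'})=2s_\epsilon\cos(2\pi\,\mu\cdot\mu'),\qquad S(M^+_\mu,M^-_{\mu'})=0 .
\end{gather*}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:mom} and Propositions~\ref{prop:gen} and~\ref{prop:sp}, every module is a sum of semisimple submodules. With Theorems~\ref{thm:exist} and~\ref{thm:c2}, this gives strong rationality. The same results and Lemma~\ref{lem:chars}(1),(2) show that every simple module is on the list, and that each class occurs at most once.

The trace functions of the simple modules span a modular invariant space~\cite{Zhu}. By Lemma~\ref{lem:chars}(3), the transform of $[V]$ contains each generic $\Theta_\mu^\epsilon$ with coefficient $\pm s_\epsilon\ne0$. By linear independence, every $M^\epsilon_\mu$ therefore exists, and $S$ can be read off from Lemma~\ref{lem:chars}(3). The number of simple modules is
\[
2^{N+1}+2^{N-1}(n-1)+2^{N-1}(n+3)=2^N(n+3).
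\]
The least weight is $h(0)=-\delta^2/8$, and $c=N-3\delta^2$. So $c-24h(0)=N$.
\end{proof}

\section{Near-group and Haagerup--Izumi categories}\label{sec:cat}

By Huang's theorem~\cite{Huang}, $\mathcal M=\Rep V$ is a modular tensor category with the data of Theorem~\ref{thm:mod}. The double braidings with the $J_\sigma$ grade it by $(\Z/2)^N$. Let $\mathcal C$ be the neutral component, that is, the centraliser of the $J_\sigma$. Put $d'=\frac12(n-\sqrt{n^2+4n})$, so that $d'^2=n+nd'$. Theorem~\ref{thm:mod} gives
\[
\dim U=\frac{2s_+}{s_++s_-}=2+d'\ne0 .
\]
So the simple extension $U$ is a connected \'etale algebra in $\mathcal C$~\cite{HKL},~\cite[Lemma~1.20]{KO}. Its modules form a spherical fusion category $\mathcal M_U$, and $\mathcal M_U^{\rm loc}\simeq\Rep U$~\cite{KO,CKM2}.

The category $\Rep U$ is pointed, with simple objects the lattice modules $U(\lambda)$, $\lambda\in D^+$. The module $U(\lambda)$ has class $\Theta^+_{\lambda+\delta/2}$. So, as a $V$-module, it is simple if $2\lambda\ne0$, and it is a sum of two distinct simple modules otherwise. Its double braiding with $J_{e_a}$ is $e^{\pi i\lambda\cdot\beta_a}$. Hence it lies in $\mathcal C$ exactly when $\lambda\in G$. In that case it has dimension $1$ in $\mathcal M_U$ and twist $e^{2\pi iq_+(\lambda)}$. We write $\mathcal C(G,q_+)$ for the resulting pointed braided category.

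For a spherical fusion category $\mathcal F$, let $I$ be the right adjoint of the forgetful functor $\mathcal Z(\mathcal F)\to\mathcal F$. We use twice that $\End I(\one)$ is isomorphic to the complexified Grothendieck ring of $\mathcal F$~\cite[Theorem~2.13]{Ostrik}.

\subsection{The near-group category}\label{ssec:ng}

\begin{theorem}\label{thm:ng}
Let $\varphi$ be any hyperbolic word, and put $\mathcal N=\mathcal C_U$.
\begin{enumerate}
\item The category $\mathcal N$ is a near-group category of type $G+n$. Its non-invertible simple object $\rho$ has dimension $d'$.
\item Up to isomorphism, $U$ is the only simple vertex operator algebra structure on $V\oplus X$ that extends $V$.
\item The centre $\mathcal Z(\mathcal N)$ is the category of local modules over $\bigoplus_\sigma J_\sigma\boxtimes U_\sigma$ in the Deligne product $\mathcal M\boxtimes(\Rep U)^{\rm rev}$. Its $n(n+3)$ simple objects are the pairs of simple modules of equal parity, modulo the free action of $(\Z/2)^N$. Their twists and normalised $S$-matrix are those of the Deligne product.
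\end{enumerate}
\end{theorem}

\begin{proof}
(1) By~\cite{DMNO}, $\mathcal Z(\mathcal M_U)\simeq\mathcal M\boxtimes(\Rep U)^{\rm rev}$, and the forgetful functor is given by the tensor product. So $I(\one)=\bigoplus_\lambda U(\lambda)^*\boxtimes U(\lambda)$, and $\mathcal M_U$ has rank
\[
\sum_{\lambda\in D^+}\dim\End_VU(\lambda)=2^N(n+1).
\]
Each of its $2^N$ graded components contains an invertible object. So $\mathcal N$ has rank $n+1$. Its simple objects are the elements of $G$ and one further object $\rho$, and $\rho^2=\sum_gg+m\rho$ for some $m\ge0$.

We have $\dim\mathcal M_U=\dim U\cdot\dim\mathcal M_U^{\rm loc}$~\cite{KO}, so $\dim\mathcal N=n(2+d')$. Hence $(\dim\rho)^2=n+nd'=d'^2$ and $m\dim\rho=nd'$. This forces $m=n$ and $\dim\rho=d'$.

(2) The free module $U\otimes X$ has dimension $1+d'$. By adjunction it contains the unit once and no other element of $G$. So it is $\one\oplus\rho$. Its endomorphism algebra is $\Hom_V(X,X\oplus X^{\otimes2})$, so $\Hom(X^{\otimes2},X)$ is one-dimensional.

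As in~\cite[\S10.4]{Ev}, a multiplication is then given on $X^{\otimes 2}$ by $\alpha e+\mu m_X$, with fixed nonzero morphisms $e\colon X^{\otimes2}\to\one$ and $m_X\colon X^{\otimes2}\to X$. Simplicity requires $\alpha\ne0$. Associativity in $\Hom(X^{\otimes3},X)$ reads $\alpha A_1+\mu^2A_2=0$, where $A_1=e\otimes1-1\otimes e$ and $A_2$ is fixed. Since $X$ is not invertible, $A_1\neq0$. So $\mu\ne0$, and $\alpha/\mu^2$ is determined. Any two solutions differ by a rescaling of $X$.

(3) The object $J_\sigma\boxtimes U_\sigma$ of the centre has the unit as underlying object. Its half-braiding is the character of the grading group defined by $\sigma$. For a graded fusion category, condensing these objects gives the centre of the neutral component~\cite{GNN}. They act freely on the second factor, so no simple object splits.
\end{proof}

\subsection{Odd trace}\label{ssec:hi}

Let $(A_\pm,q_\pm)$ be metric groups of odd orders $n$ and $n+4$, with bilinear forms $b_\pm$. Consider modular data indexed by two special labels, by $(A_+\setminus0)/\{\pm1\}$ and by $(A_-\setminus0)/\{\pm1\}$, of the form
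\begin{equation}\label{eq:graft}
\begin{gathered}
T=\operatorname{diag}\big(1,1,e^{2\pi iq_+},e^{2\pi iq_-}\big),\\
S\propto\begin{pmatrix}
\frac{\mathsf a-\mathsf b}2&\frac{\mathsf a+\mathsf b}2&\mathsf a&\mathsf b\\[2pt]
\frac{\mathsf a+\mathsf b}2&\frac{\mathsf a-\mathsf b}2&\mathsf a&-\mathsf b\\
\mathsf a&\mathsf a&2\mathsf a\cos2\pi b_+&0\\
\mathsf b&-\mathsf b&0&-2\mathsf b\cos2\pi b_-
\end{pmatrix},\qquad\frac{\mathsf b}{\mathsf a}=\pm\sqrt{\frac n{n+4}} .
\end{gathered}
\end{equation}
The first two entries in the first row of the relation $STS\propto T^{-1}ST^{-1}$ give
\[
\mathsf a\sum_{A_+}e^{2\pi iq_+}=-\mathsf b\sum_{A_-}e^{2\pi iq_-}.
\]
So the two forms determine the data, which we call $\mathfrak D(q_+,q_-)$. The Galois automorphism that raises roots of unity to the power $j$ takes it to $\mathfrak D(jq_+,jq_-)$. The residues of $j$ modulo $n$ and modulo $n+4$ can be prescribed independently.

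The data of Evans--Gannon has this form, with $\mathsf b/\mathsf a>0$. For their near-group factor $\mathfrak D_n$ both groups are cyclic~\cite[Proposition~7]{EG14},~\cite[\S11]{Ev}. For $\mathcal D^\omega\Hg_\nu$, the group $A_-$ is cyclic of order $\nu^2+4$, and $A_+$ is the metric group of $\mathcal Z(\mathrm{Vec}^\omega_{\Z_\nu})$~\cite[\S3]{EG11}. The latter has two generators, in terms of which the form is $(\omega u^2+\nu uv)/\nu^2$.

\begin{theorem}\label{thm:odd}
Suppose that $n$ is odd.
\begin{enumerate}
\item We have $\Rep V\simeq\langle J_\sigma\rangle\boxtimes\mathcal C$ and $\mathcal Z(\mathcal N)\simeq\mathcal C\boxtimes\mathcal C(G,q_+)^{\rm rev}$. The factor $\mathcal C$ has rank $n+3$ and modular data $\mathfrak D(q_+,q_-)$, for the metric groups $G^\pm$ of \S\ref{sec:not}.
\item The category $\mathcal C$ is a Drinfeld centre if and only if $G$ has a Lagrangian subgroup.
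\item Let $H\subset G$ be Lagrangian, of order $\nu$. Then $\mathcal C\simeq\mathcal Z(\mathcal F)$ for a spherical fusion category $\mathcal F$ with simple objects $g$ and $g\varrho$, $g\in G/H$, where
\[
\varrho g=g^{-1}\varrho,\qquad \varrho^2=\one+\sum_gg\varrho,\qquad\dim\varrho=\tfrac12\big(\nu-\sqrt{\nu^2+4}\big).
\]
The pointed part of $\mathcal F$ is the condensation of $\mathcal C(G,q_+)$ by $H$, so its centre is $\mathcal C(G,q_+)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The matrix $K$ is invertible modulo $2$. So the $J_\sigma$ generate a modular subcategory, which splits off~\cite{Muger}. The formula for $\mathcal Z(\mathcal N)$ follows from~\cite{DMNO}. The simple objects of $\mathcal C$ are $V$, $X$ and the $M^\pm_{\ee^\pm+g}$ with $g\in(G^\pm\setminus0)/\{\pm1\}$. We have $h(\ee^+)=0$, $h(\ee^-)=1$ and $\ee^\pm\cdot g\in\Z$. So Theorem~\ref{thm:mod} gives~\eqref{eq:graft} with $\mathsf a=s_+$ and $\mathsf b=-s_-$.

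(2) By (1), $\mathcal C$ is Witt equivalent to $\mathcal C(G,q_+)$. That class is trivial exactly when $G$ has a Lagrangian subgroup~\cite[\S5]{DMNO}.

(3) The algebra $A=\bigoplus_{h\in H}U(h)$ is Lagrangian in $\mathcal C$. So $\mathcal F=\mathcal C_A$ has centre $\mathcal C$, with $I(\one)=A$~\cite{DMNO}. As $U(h)\cong U(-h)$ over $V$, the complexified Grothendieck ring of $\mathcal F$ is
\begin{equation}\label{eq:ring}
\End_V(A)\cong\C^2\oplus M_2(\C)^{(\nu-1)/2}.
\end{equation}
In particular $\mathcal F$ has rank $2\nu$.

The category $\mathcal F$ is the de-equivariantisation of $\mathcal N$ by $H$~\cite{DGNO}. The image of $G$ is a group $G/H$ of $\nu$ invertible objects, and these span the stated condensation. The other $\nu$ simple objects are the constituents of the image of $\rho$, and they form one orbit under the dual group of $H$. That image has a $\nu$-dimensional endomorphism algebra, so each constituent occurs once. Each therefore has dimension $d'/\nu$ and Frobenius--Perron dimension $d=\frac12(\nu+\sqrt{\nu^2+4})$.

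We now follow the argument of~\cite[\S10.3]{Ev} for $\nu=3$, with~\eqref{eq:ring} replacing the case analysis. Let $\varrho$ be one of these constituents. Since $d^2=1+\nu d$ and $d$ is irrational, $\varrho\varrho^*$ and $\varrho^*\varrho$ each contain exactly one invertible object. So $G/H$ acts simply transitively on the constituents from either side, and $\varrho g=\theta(g)\varrho$ for an automorphism $\theta$. Taking duals gives $\theta^2=1$.

Each $\theta$-invariant character of $G/H$ gives a central idempotent that cuts out a summand $\C^2$ of the Grothendieck ring. By~\eqref{eq:ring} there is only one such character, so $\theta$ is inversion. Write $\varrho^*=g_0\varrho$. Then $\varrho=\varrho^{**}=g_0^2\varrho$, so $g_0=1$. Thus $\varrho^2=\one+m\varrho$, where $m\in\N[G/H]$ has coefficient sum $\nu$. Since $\varrho^2$ commutes with every $g$, we have $g^2m=m$. As $\nu$ is odd, $m=\sum_gg$.
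\end{proof}

\begin{corollary}\label{cor:all}
Let $\nu\ge3$ be odd, let $\omega\in\Z_\nu$, and put $g=\gcd(\omega,\nu)$. For the word $\varphi=L^gR^{\nu^2/g}$, a Galois conjugate of $\mathcal C$ has modular data $\mathcal D^\omega\Hg_\nu$. It is the centre of a fusion category with the Haagerup--Izumi fusion rules for $\Z_\nu$, whose pointed associator has order $\nu/g$.
\end{corollary}

\begin{proof}
Put $b=\nu^2/g$. Here $N=g$ and $r^{\mathsf T}Kr=\sum_a(r_a-r_{a+1})^2+br_N^2$. This is the orthogonal sum of the root lattice $A_{g-1}$ and a lattice of rank one and norm $b$. So $G\cong\Z_g\times\Z_b$, with $q_+(i,j)=-i^2/g+j^2/b$.

The element $h=\frac12(1,\nu/g)$ generates a Lagrangian subgroup $H\cong\Z_\nu$. Together with $f=(0,1)$ it generates $G$, and
\[
q_+(uf+vh)=(gu^2+\nu uv)/\nu^2 .
\]
So $(G,q_+,H)$ is the centre of $\mathrm{Vec}_{\Z_\nu}$ with twist $g$, together with its standard Lagrangian subgroup. This twist has order $\nu/g$.

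The entries of $\varphi+1$ include $2$ and the odd number $g$, so $G^-$ is cyclic. Any two nondegenerate forms on it are unit multiples of each other. Choose $j$ prime to $n(n+4)$ such that $jg\equiv\omega\pmod\nu$ and $jq_-$ is the form used in $\mathcal D^\omega\Hg_\nu$. Then $\mathfrak D(jq_+,jq_-)=\mathcal D^\omega\Hg_\nu$. Now apply this Galois automorphism to Theorem~\ref{thm:odd}(3).
\end{proof}

The values $g=\nu$ and $g=1$ correspond to the two families of Evans--Riesen. For composite $\nu$, the remaining twists come from words outside both families.

\section{The conjecture for odd \texorpdfstring{$k$}{k}}\label{sec:conj}

\begin{corollary}
For every $k\ge3$, the algebra $V_k$ is strongly rational. It has $2k+2$ simple modules, with the characters and $S$-matrix of~\cite[\S4]{Ev}. The sum $V_k\oplus M_{\chi_3}$ is a simple vertex operator algebra, unique up to isomorphism. For odd $k\ge5$, all four parts of~\cite[Conjecture~11.1]{Ev} hold.
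\end{corollary}

\begin{proof}
Take $N=1$, so that $V\cong V_k$ by Theorem~\ref{thm:exist}. The lattices $Q^\pm$ have norms $2n$ and $2(n+4)$. So the classes in Theorem~\ref{thm:mod} give Flohr's characters, with $J_1=M_{\chi_1}$ and $X=M_{\chi_3}$. Proposition~\ref{prop:sp} and Theorem~\ref{thm:ng}(2) give the extension and its uniqueness, which is part~(2) of the conjecture.

Let $k$ be odd. The current $J_1$ has twist $e^{2\pi i\cdot3n/4}$ and dimension $-1$, so its self-braiding is $i^n$. It therefore generates $\mathrm{Sem}$ for $n\equiv1\pmod 4$ and $\overline{\mathrm{Sem}}$ for $n\equiv3\pmod4$. Both groups $G^\pm$ are cyclic, so $\mathfrak D(q_+,q_-)$ is a Galois conjugate of $\mathfrak D_n$. Parts~(1) and~(3) now follow from Theorems~\ref{thm:ng}(1) and~\ref{thm:odd}(1). Part~(4) is Theorem~\ref{thm:odd}(3), together with the case $g=1$ of Corollary~\ref{cor:all}.
\end{proof}

\begin{thebibliography}{99}\small
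\bibitem{BKV} B.~Bakalov, V.~Kac, A.~Voronov, Cohomology of conformal algebras, \emph{Comm. Math. Phys.} 200 (1999).
\bibitem{BFL} M.~Bershtein, B.~Feigin, A.~Litvinov, Coupling of two conformal field theories and Nakajima--Yoshioka blow-up equations, \emph{Lett. Math. Phys.} 106 (2016).
\bibitem{CG} T.~Creutzig, D.~Gaiotto, Vertex algebras for S-duality, \emph{Comm. Math. Phys.} 379 (2020).
\bibitem{CJORY} T.~Creutzig, C.~Jiang, F.~Orosz Hunziker, D.~Ridout, J.~Yang, Tensor categories arising from the Virasoro algebra, \emph{Adv. Math.} 380 (2021).
\bibitem{CKM} T.~Creutzig, S.~Kanade, R.~McRae, Gluing vertex algebras, \emph{Adv. Math.} 396 (2022).
\bibitem{CKM2} T.~Creutzig, S.~Kanade, R.~McRae, Tensor categories for vertex operator superalgebra extensions, \emph{Mem. Amer. Math. Soc.} 295 (2024).
\bibitem{DMNO} A.~Davydov, M.~M\"uger, D.~Nikshych, V.~Ostrik, The Witt group of non-degenerate braided fusion categories, \emph{J. Reine Angew. Math.} 677 (2013).
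\bibitem{DL} C.~Dong, J.~Lepowsky, \emph{Generalized Vertex Algebras and Relative Vertex Operators}, Birkh\"auser, 1993.
\bibitem{DF} V.~Dotsenko, V.~Fateev, Four-point correlation functions and the operator algebra in 2D conformal invariant theories with central charge $c\le1$, \emph{Nucl. Phys. B} 251 (1985).
\bibitem{DGNO} V.~Drinfeld, S.~Gelaki, D.~Nikshych, V.~Ostrik, On braided fusion categories I, \emph{Selecta Math.} 16 (2010).
\bibitem{Ev} D.~E.~Evans, A vertex operator algebra for the S-fold realisation of a non-unitary Haagerup--Izumi modular fusion category, arXiv:2610.26341.
\bibitem{EvW} D.~E.~Evans, Haagerup--Izumi modular data from hyperbolic words: S-fold TQFTs, central charge, torsion and the Bethe vacua, arXiv:2610.18512.
\bibitem{EG11} D.~E.~Evans, T.~Gannon, The exoticness and realisability of twisted Haagerup--Izumi modular data, \emph{Comm. Math. Phys.} 307 (2011).
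\bibitem{EG14} D.~E.~Evans, T.~Gannon, Near-group fusion categories and their doubles, \emph{Adv. Math.} 255 (2014).
\bibitem{ER} D.~E.~Evans, A.~Riesen, Vertex operator algebra realizations of untwisted Haagerup--Izumi centers, arXiv:2610.32928.
\bibitem{FF} B.~Feigin, D.~Fuchs, Representations of the Virasoro algebra, in \emph{Representation of Lie Groups and Related Topics}, Gordon and Breach, 1990.
\bibitem{Flohr} M.~Flohr, $\mathcal W$-algebras, new rational models and completeness of the $c=1$ classification, \emph{Comm. Math. Phys.} 157 (1993).
\bibitem{FS} I.~Frenkel, K.~Styrkas, Modified regular representations of affine and Virasoro algebras, VOA structure and semi-infinite cohomology, \emph{Adv. Math.} 206 (2006).
\bibitem{FZ} I.~Frenkel, M.~Zhu, Vertex algebras associated to modified regular representations of the Virasoro algebra, \emph{Adv. Math.} 229 (2012).
\bibitem{GK} D.~Gang, D.~Kim, Generalized non-unitary Haagerup--Izumi modular data from 3D S-fold SCFTs, \emph{JHEP} (2023).
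\bibitem{GKL} D.~Gang, D.~Kim, S.~Lee, A non-unitary bulk-boundary correspondence: non-unitary Haagerup RCFTs from S-fold SCFTs, \emph{SciPost Phys.} 17 (2024).
\bibitem{GSY} T.~Gannon, A.~Schopieray, H.~Yadav, On Haagerup--Izumi fusion categories, arXiv:2609.25185.
\bibitem{GNN} S.~Gelaki, D.~Naidu, D.~Nikshych, Centers of graded fusion categories, \emph{Algebra Number Theory} 3 (2009).
\bibitem{HuangTC} T.-C.~Huang, Cyclic Haagerup--Izumi fusion categories at every odd order, arXiv:2609.15986.
\bibitem{Huang} Y.-Z.~Huang, Rigidity and modularity of vertex tensor categories, \emph{Commun. Contemp. Math.} 10 (2008).
\bibitem{Huang09} Y.-Z.~Huang, Cofiniteness conditions, projective covers and the logarithmic tensor product theory, \emph{J. Pure Appl. Algebra} 213 (2009).
\bibitem{HKL} Y.-Z.~Huang, A.~Kirillov, J.~Lepowsky, Braided tensor categories and extensions of vertex operator algebras, \emph{Comm. Math. Phys.} 337 (2015).
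\bibitem{IK} K.~Iohara, Y.~Koga, \emph{Representation Theory of the Virasoro Algebra}, Springer, 2011.
\bibitem{JS} K.~Jeong, H.~Sohn, Non-unitary Haagerup-like TQFTs and RCFTs from generalized S-fold SCFTs, arXiv:2608.11946.
\bibitem{KO} A.~Kirillov, V.~Ostrik, On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories, \emph{Adv. Math.} 171 (2002).
\bibitem{Li} H.~Li, Symmetric invariant bilinear forms on vertex operator algebras, \emph{J. Pure Appl. Algebra} 96 (1994).
\bibitem{McRaeO} R.~McRae, On the tensor structure of modules for compact orbifold vertex operator algebras, \emph{Math. Z.} 296 (2020).
\bibitem{McRaeD} R.~McRae, Deligne tensor products of categories of modules for vertex operator algebras, arXiv:2304.14023.
\bibitem{Miy04} M.~Miyamoto, Modular invariance of vertex operator algebras satisfying $C_2$-cofiniteness, \emph{Duke Math. J.} 122 (2004).
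\bibitem{MiyC1} M.~Miyamoto, $C_1$-cofiniteness and fusion products for vertex operator algebras, in \emph{Conformal Field Theories and Tensor Categories}, Springer, 2014.
\bibitem{Miy} M.~Miyamoto, $C_2$-cofiniteness of cyclic-orbifold models, \emph{Comm. Math. Phys.} 335 (2015).
\bibitem{MPS} S.~Morrison, E.~Peters, N.~Snyder, Categories generated by a trivalent vertex, \emph{Selecta Math.} 23 (2017).
\bibitem{Muger} M.~M\"uger, On the structure of modular categories, \emph{Proc. London Math. Soc.} 87 (2003).
\bibitem{Ostrik} V.~Ostrik, Pivotal fusion categories of rank 3, \emph{Mosc. Math. J.} 15 (2015).
\bibitem{RW} D.~Radchenko, C.~Wheeler, Real quadratic fields and finite quantum dilogarithms I, arXiv:2609.21892.
\bibitem{Zhu} Y.~Zhu, Modular invariance of characters of vertex operator algebras, \emph{J. Amer. Math. Soc.} 9 (1996).
\end{thebibliography}

\end{document}
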